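\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{babel}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\ddb}{i\partial\bar\partial}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
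\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Foliations with singular K\"ahler--Einstein metrics]{Twisted logarithmic $p$-forms and foliations with singular transverse K\"ahler--Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the foliations on quasi-projective manifolds that carry a transverse K\"ahler--Einstein metric of negative curvature, with no condition on the metric at infinity. Each is the intersection of an algebraic fibration and a foliation defined by a Hermitian symmetric factor of an integral period map. This gives a version of Touzet's structure theorem in every codimension, for nef subsheaves of maximal numerical dimension on logarithmic pairs and on lc varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective manifold and $L$ a pseudoeffective line bundle. A non-zero section $u\in H^0(X,\Omega^p_X\otimes L^\star)$ is subject to two restrictions. Its kernel
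$$
S_u=\{\xi\in T_X : i_\xi u=0\}
$$
is a foliation, by Demailly \cite{Dem02}. Moreover the numerical dimension satisfies $\nu(L)\leq p$, by Mourougane and Boucksom \cite{Mou98,Bou02}, who refined Bogomolov's inequality $\kappa(L)\leq p$. Cao and H\"oring \cite{CH22} extended the first statement to klt spaces and raised the problem of logarithmic poles. The second statement holds for logarithmic forms by \cite{LMPQZ26}.

One would like to know which foliations arise. If $\kappa(L)=p$, Bogomolov's argument shows that the leaves are the fibres of a rational map. For $p=1$ the failure of abundance is completely understood:

\begin{thm}\cite{Tou13,Tou16}\label{theorem-touzet}
Let $X$ be a projective manifold, and let $L\subset\Omega^1_X$ be a saturated pseudoeffective subsheaf of rank one with $\kappa(L)\neq\nu(L)$. Then $\kappa(L)=-\infty$, $\nu(L)=1$, and the foliation is pulled back from a tautological foliation on the quotient of a polydisc by an irreducible lattice.
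\end{thm}

Touzet also treats logarithmic $1$-forms. His proof constructs a transverse hyperbolic metric and then applies the classification of rank two local systems \cite{CS08}. Pereira, Rousseau and Touzet \cite{PRT21} point out the lack of a comparable structure theorem for $p\geq2$. We propose the following description.

\begin{definition}\label{definition-standard}
A foliation $\sF$ of codimension $p$ on a quasi-projective variety is \emph{standard} if there are a smooth dense Zariski open set $U$, a smooth morphism $f:U\to B$, a bounded symmetric domain $\sH$, a representation $\rho:\pi_1(U)\to\Aut(\sH)$ and a $\rho$-equivariant holomorphic submersion $\Phi:\widetilde U\to\sH$ such that:
\begin{itemize}
\item[(a)] $\dim B+\dim\sH=p$ and $\sF|_U=\ker df\cap\ker d\Phi$.
\item[(b)] Every rational first integral of $\sF$ is constant on the general fibres of $f$.
\item[(c)] Let $U'\to U$ be a finite \'etale cover on which $\rho$ takes values in $\Aut^0(\sH)=\prod G_i$, with $G_i$ simple. Then each component $\rho_i$ is Zariski dense, is quasi-unipotent at infinity, and satisfies $H^1(U',\Ad\rho_i)=0$. The real variation of Hodge structure $\Ad\rho_i$ defined by $\Phi$ is a direct summand of a polarised variation defined over $\mathbb Z$.
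\end{itemize}
Either $B$ or $\sH$ may be a point.
\end{definition}

Our main result is a classification that allows arbitrary singularities of the foliation and of the metric along a divisor.

\begin{thm}\label{theorem-main}
Let $\sF$ be a regular holomorphic foliation on a quasi-projective manifold. If $\sF$ admits a transverse K\"ahler metric $T$ with $\Ric T=-T$, then $\sF$ is standard.
\end{thm}

Conversely, a standard foliation has such a metric on a Zariski open set. Indeed, one can add to the Bergman metric of $\sH$ the pull-back of a product of Poincar\'e metrics by a generically finite map $B\dashrightarrow(\C\setminus\{0,1\})^{\dim B}$. For twisted forms we obtain a statement whose hypothesis is purely numerical:

\begin{thm}\label{theorem-log}
Let $X$ be a projective manifold, $E$ a snc divisor, $L$ a line bundle, and
$$
u\in H^0(X,\Omega_X^p(\log E)\otimes L^\star)
$$
a non-zero section, with $p\geq1$. Assume that $M=L-D$ is nef of numerical dimension $p$ for some effective $\Q$-divisor $D$.

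Then $S_u$ is a standard foliation of codimension $p$. If $\sH$ is a point, then $\kappa(M)=\kappa(L)=p$. Otherwise $\kappa(M)=\kappa(L)=-\infty$.
\end{thm}

\begin{cor}\label{corollary-lc}
Let $Y$ be a normal projective variety with lc singularities. Let $\sA\subset\Omega_Y^{[p]}$ be a $\Q$-Cartier reflexive subsheaf of rank one which is nef of numerical dimension $p\geq1$. Then its kernel is a standard foliation of codimension $p$. Either $\kappa(\sA)=p$ and the leaves are algebraic, or $\kappa(\sA)=-\infty$ and $\dim\sH>0$.
\end{cor}

The closest earlier result in higher codimension is due to Claudon and Touzet \cite{CT}, following \cite[Thm.E]{PRT21}. They obtain a de Rham type decomposition for regular foliations on compact manifolds with a smooth transverse K\"ahler metric of quasi-negative Ricci curvature. This is a foliated form of the theorems of Nadel \cite{Nad90} and Frankel \cite{Fra95} on universal covers of canonically polarised manifolds. Transverse hyperbolic structures with poles, which form the case $p=1$ of Theorem \ref{theorem-main}, are studied in \cite{Tou16,LPRT22}.

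The difficulty in our setting is that the metric on an algebraic transversal is incomplete and its curvature is not controlled. Local Killing fields need not integrate to a group action, and they might have poles at the boundary. The main technical step is a version of the Nadel--Frankel theorem that needs neither completeness nor a curvature bound:

\begin{thm}\label{theorem-killing}
Let $(S,g)$ be a parabolic K\"ahler manifold of finite volume with $\Ric g=-g$. Let $\fh$ be a locally constant sheaf of Lie algebras of holomorphic Killing fields. Then there are a parallel splitting $T_S=N_1\oplus N_2$ and a bounded symmetric domain $\sH$ such that, in the corresponding local products $S_1\times S_2$, the factor $S_1$ is an open subset of $\sH$ and $\fh$ is the Lie algebra of $\Aut(\sH)$ acting on $S_1$.
\end{thm}

By Lemma \ref{lemma-schwarz}, every negative K\"ahler--Einstein metric on a quasi-projective manifold satisfies these hypotheses. The proof uses no harmonic maps. We evaluate the Casimir element of $\fh$ to get a holomorphic symmetric tensor, and show that it satisfies a refined Kato inequality. This inequality justifies the integration by parts in Bochner's formula.

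For $p=1$ Touzet needs no nefness assumption, and the period domain is a polydisc. We do not prove that the whole period domain in (c) is Hermitian symmetric, and we leave the following problem open.

\begin{question}
Does the conclusion of Theorem \ref{theorem-log} on $S_u$ and $\kappa(L)$ hold for every pseudoeffective $L$ with $\nu(L)=p$?
\end{question}

\section{Notation and terminology}

Manifolds are connected, and $\widetilde U$ is the universal cover of $U$. For a reduced divisor $E$, we write $|s_E|$ for the norm of its canonical section in a smooth metric, scaled to be small. We use non-pluripolar products of currents as in \cite{BEGZ10}.

Let $\sF$ be a regular foliation. A tensor on its complexified normal bundle is \emph{basic} if it is locally pulled back from the space of leaves. A \emph{transverse K\"ahler--Einstein metric} is a $(1,1)$-form $T$ which is locally the pull-back of a K\"ahler form on the space of leaves with $\Ric T=-T$. Such a metric is real-analytic.

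If $u$ is an $L^\star$-valued $(p,0)$-form and $h=e^{-\phi}$ is a metric on $L$, we put
$$
\{u,u\}=i^{p^2}e^\phi\, u\wedge\bar u,\qquad D'u=e^{-\phi}\partial(e^\phi u).
$$

A Riemannian manifold is \emph{parabolic} if there are compactly supported Lipschitz functions $0\leq\chi_j\leq1$ with $\chi_j\to1$ almost everywhere and $\int|d\chi_j|^2\to0$. On a K\"ahler manifold this property survives the removal of a proper complex analytic subset, since such a subset has zero capacity.

We use two theorems of Nomizu \cite{Nom60} on real-analytic metrics. First, the local Killing fields form a locally constant sheaf. Second, a tangent vector to the orthonormal frame bundle which annihilates the components of all the covariant derivatives $\nabla^j\mathrm{Rm}$, $j\geq0$, is induced by a local Killing field.

\section{Twisted logarithmic forms and K\"ahler--Einstein metrics}

The first lemma is a variant, for nef classes, of a theorem of Berman and Guenancia \cite{BG14}. The estimates follow Tsuji \cite{Tsu88} and P\u aun \cite{Pau08}.

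\begin{lemma}\label{lemma-MA}
Let $(S,\omega)$ be a compact K\"ahler manifold of dimension $d$, and let $E=\sum E_i$ be a snc divisor contained in a reduced divisor $Z$. Let $\theta$ be a smooth form in a nef class. Assume that some K\"ahler current $\theta+\ddb\varrho_0$ is smooth on $S\setminus Z$. Let
$$
\mu=e^f|s_E|^{-2}\omega^d,
$$
where $f$ is quasi-psh, $e^f$ is continuous, and $f$ is smooth outside its polar set, which is contained in $Z$.

Then there is a $\theta$-psh function $\psi$, smooth on $S\setminus Z$, such that
$$
(\theta+\ddb\psi)^d=e^\psi\mu\ \text{ on }S\setminus Z,\qquad \int_S e^\psi\mu=\int_S\theta^d .
$$
\end{lemma}

\begin{proof}
Let $\Lambda=\prod_i\log^2|s_{E_i}|^2$. For $c_0>0$ small, the function $\varrho=\varrho_0+c_0(\log|s_Z|^2-\log\Lambda)$ satisfies on $S\setminus Z$
$$
\theta+\ddb\varrho\geq c\,\omega,\qquad (\theta+\ddb\varrho)^d\geq c\,\Lambda^{-1}|s_E|^{-2}\omega^d .
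$$
For $0<t<1$, let $f_t$ and $g_t$ be regularised maxima of $\log t$ with $f$ and $\log|s_E|^2$ respectively. Their complex Hessians are $\geq-C\omega$. By the Aubin--Yau theorem there are K\"ahler forms
$$
\omega_t=\theta+t\omega+\ddb\psi_t,\qquad \omega_t^d=e^{\psi_t+f_t-g_t}\omega^d .
$$
The total masses are bounded, so Jensen's inequality gives $\sup\psi_t\leq C$.

Fix $0<\eta\leq1$ and a smooth $(\theta+t\omega)$-psh function $v\leq0$. The function $\psi_t-(1-\eta)v-\eta\varrho$ attains its minimum on $S\setminus Z$. At that point $\omega_t\geq\eta(\theta+\ddb\varrho)$, hence $e^{\psi_t}\geq c_\eta\Lambda^{-1}\geq c'_\eta e^{\eta\varrho}$. By Demailly's regularisation we can let $v$ approximate $V_\theta$, the largest non-positive $\theta$-psh function. We obtain
\begin{equation}\label{lower}
\psi_t\geq(1-\eta)V_\theta+\eta\varrho-C_\eta .
\end{equation}

The Aubin--Yau inequality and the lower bounds on the Hessians give
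$$
\Delta_{\omega_t}(\log\tr_\omega\omega_t+g_t)\geq-C\tr_{\omega_t}\omega .
$$
For a large constant $A$, consider $H=\log\tr_\omega\omega_t+g_t-A(\psi_t-\varrho)$. At its maximum we have $\tr_{\omega_t}\omega\leq C$, so the equation gives $\tr_\omega\omega_t\leq Ce^{-g_t}$ there. Thus $H\leq C$, by \eqref{lower} with $\eta=1$. By the Evans--Krylov and Schauder estimates, a subsequence of $\psi_t$ converges smoothly on $S\setminus Z$ to a solution $\psi$.

Finally, \eqref{lower} and the monotonicity of masses \cite[Thm.1.16]{BEGZ10} show that
$$
(1-\eta)^d\int\theta^d\leq\int e^\psi\mu\leq\int\theta^d
$$
for every $\eta$.
\end{proof}

The next proof starts from the Monge--Amp\`ere method of \cite{Mou98,Bou02,LMPQZ26} and analyses its equality case. Restricting to complete intersections, where the class is big, prevents the mass from escaping into $E$.

\begin{proposition}\label{proposition-KE}
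In the situation of Theorem \ref{theorem-log}, the sheaf $S_u$ is a foliation of codimension $p$. It has a transverse K\"ahler--Einstein metric on a dense Zariski open set.
\end{proposition}

\begin{proof}
After blowing up and enlarging $E$, we may assume that $E$ contains the support of $D$ and the zeros of $u$. Let $h_0=e^{-\phi_0}$ be a metric on $L$ with curvature $\theta+2\pi[D]$, where $\theta$ is smooth. Let $\omega$ be the Fubini--Study form of an embedding of $X$, and put
$$
n=\dim X,\qquad k=n-p,\qquad V=\int_X\theta^p\wedge\omega^k>0,\qquad \mu=\{u,u\}_0\wedge\omega^k .
$$
If $k=0$, Lemma \ref{lemma-MA} proves the proposition. So we assume $k\geq1$.

\medskip

{\em Step 1: Approximate solutions.} For $0<\epsilon<1$, Lemma \ref{lemma-MA} gives a current $\omega_\epsilon=\theta+\epsilon\omega+\ddb\varphi_\epsilon$, which is a K\"ahler form on $X\setminus E$, with
$$
\omega_\epsilon^n=\tbinom np\epsilon^k\mu_\epsilon,\qquad \mu_\epsilon=e^{\varphi_\epsilon}|s_E|^{2\epsilon^2}\mu .
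$$
Since $\nu(M)=p$, we have $\int\mu_\epsilon\to V$. In particular $\sup\varphi_\epsilon\leq C$. Equip $L$ with the weight $\phi_\epsilon=\phi_0+\varphi_\epsilon+\epsilon^2\log|s_E|^2$, so that $\mu_\epsilon=\{u,u\}_\epsilon\wedge\omega^k$. On $X\setminus E$ we have Demailly's identity
$$
\ddb\{u,u\}_\epsilon=\{D'_\epsilon u,D'_\epsilon u\}_\epsilon+\ddb\phi_\epsilon\wedge\{u,u\}_\epsilon ,
$$
and $\ddb\phi_\epsilon\geq\omega_\epsilon-(\epsilon+C\epsilon^2)\omega$.

Integrate the identity against $\chi_j^2\omega^{k-1}$, where $\chi_j=(1+j^{-1}\log|s_E|^2)_+$. The form $\partial\log|s_E|^2\wedge u$ has logarithmic poles, so it is $L^2$ for the weight $\phi_\epsilon$. Hence $\|\partial\chi_j\wedge u\|_\epsilon\to0$ as $j\to\infty$. By Stokes and Cauchy--Schwarz,
\begin{equation}\label{bochner}
\int_{X\setminus E}\Big(\tfrac12\{D'_\epsilon u,D'_\epsilon u\}_\epsilon+\omega_\epsilon\wedge\{u,u\}_\epsilon\Big)\wedge\omega^{k-1}\leq\epsilon\,(V+o(1)).
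\end{equation}

\medskip

{\em Step 2: The equality case.} At a point of $X\setminus E$, choose an $\omega$-orthonormal coframe $\xi_j$ and write
$$
\omega_\epsilon=i\sum\lambda_j\,\xi_j\wedge\bar\xi_j,\qquad \{u,u\}_\epsilon=p!\,i^{p^2}\sum u_I\bar u_J\,\xi_I\wedge\bar\xi_J .
$$
The equation reads $\prod\lambda_j=\epsilon^k|u|^2$, where $|u|^2=\sum|u_I|^2$. Set
$$
w_I=\frac{|u_I|^2}{|u|^2},\qquad x_I=\frac{\prod_{j\in I}\lambda_j}{|u|^2},\qquad a=\frac1{k\epsilon}\sum_Iw_I\sum_{j\notin I}\lambda_j,\qquad b=\sum_Ix_I .
$$
The inequality of arithmetic and geometric means gives
\begin{equation}\label{amgm}
a\geq\sum_Iw_Ix_I^{-1/k}\geq b^{-1/k}.
\end{equation}
We have $\epsilon a\mu_\epsilon=\omega_\epsilon\wedge\{u,u\}_\epsilon\wedge\omega^{k-1}$ and $b\mu_\epsilon=\omega_\epsilon^p\wedge\omega^k$. So both $\int a\mu_\epsilon$ and $\int b\mu_\epsilon$ are at most $V+o(1)$. It follows that the integral of
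$$
k(a-b^{-1/k})+(kb^{-1/k}+b-k-1)
$$
against $\mu_\epsilon$ tends to zero. Both summands are non-negative. Hence $\int|b-1|\mu_\epsilon\to0$, and $ab^{1/k}\to1$ in $\mu_\epsilon$-measure.

Let $I_0$ maximise $x_I$, so that $b/x_I\geq2$ for $I\neq I_0$. By \eqref{amgm}, both $w_{I_0}$ and $x_{I_0}/b$ tend to $1$ in measure. Since $|\omega_\epsilon^p-\{u,u\}_\epsilon|\,\omega^n\leq C(1+b)\mu_\epsilon$, we conclude that
\begin{equation}\label{equality}
\int(1-w_{I_0})\,\mu_\epsilon\to0,\qquad \int_{X\setminus E}\big|\omega_\epsilon^p-\{u,u\}_\epsilon\big|\,\omega^n\to0 .
\end{equation}

\medskip

{\em Step 3: Restriction to transversals.} Let $S\subset X$ be a general linear section of dimension $p$. Then $M|_S$ is nef and big, and $\int_S\theta^p=V$. By Kodaira's lemma, Lemma \ref{lemma-MA} applies to $\mu_S=\{u,u\}_0|_S$. It gives a solution $\psi_S$ which is smooth outside a divisor $Z_S$. We include in $Z_S$ the zeros of the top form $u|_S$. Applying Kodaira's lemma to the generic member of the family, we arrange that the sets $S\setminus Z_S$ are the fibres of a Zariski open subset $\mathcal S$ of the incidence variety.

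The comparison principle \cite[Cor.2.3]{BEGZ10} in the class of $\theta+\epsilon\omega$ gives
$$
\int_{\{\varphi_\epsilon<\psi_S\}}e^{\psi_S}\mu_S\leq\int_{\{\varphi_\epsilon<\psi_S\}\setminus E}\omega_\epsilon^p+\Big(\int_S(\theta+\epsilon\omega)^p-\int_{S\setminus E}\omega_\epsilon^p\Big).
$$
By Crofton's formula, $\omega^k$ is the average of the currents $[S]$. So the average of the bracket tends to zero. Since $\{u,u\}_\epsilon|_S\leq e^{\varphi_\epsilon}\mu_S$, we deduce from \eqref{equality} that, along a subsequence,
$$
\int_S(e^{\psi_S}-e^{\varphi_\epsilon})_+\,\mu_S\to0\qquad\text{for almost every }S .
$$
In particular $\sup\varphi_\epsilon$ does not tend to $-\infty$. We may therefore assume that $\varphi_\epsilon$ converges in $L^1$ and almost everywhere to a $\theta$-psh function $\varphi$. Then $\varphi|_S\geq\psi_S$ for almost every $S$. On the other hand $\int_Se^{\psi_S}\mu_S=V$, while $\int_Xe^\varphi\mu\leq V$ by Fatou's lemma. Thus $\varphi|_S=\psi_S$ for almost every $S$.

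\medskip

{\em Step 4: Conclusion.} The squared distance from $u/|u|$ to the cone of decomposable forms is independent of $\epsilon$ and is at most $1-w_{I_0}$. By \eqref{equality} and Fatou's lemma, $u$ is decomposable. So $S_u$ has corank $p$.

Put $\phi=\phi_0+\varphi$. By \eqref{bochner} we have $\partial(e^\phi u)=0$ on $X\setminus E$, so $S_u$ is integrable. In a local frame of $L$ in which $u=dz_1\wedge\dots\wedge dz_p$, this equation says that $\phi$ depends only on $z=(z_1,\dots,z_p)$.

Let $U\subset X$ be the image of $\mathcal S$; it is Zariski open. The plaque through a point of $U$ meets $S\setminus Z_S$ for a non-empty open set of sections $S$. One of these satisfies $\varphi|_S=\psi_S$. Hence $\phi(z)$ is smooth on $U$ and
$$
(\ddb\phi)^p=i^{p^2}e^\phi\,u\wedge\bar u .
$$
Therefore $T=\ddb\phi$ is a transverse K\"ahler--Einstein metric.
\end{proof}

\section{Killing fields of incomplete metrics}

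In this section $(S,g)$ and $\fh$ are as in Theorem \ref{theorem-killing}. We view $\fh$ as a Lie algebra of vector fields on $\widetilde S$, normalised by $\pi_1(S)$. Hermitian products are linear in the first variable, $\nabla$ is the $(1,0)$-part of the Chern connection, and $\Delta=\tr_g\ddb$.

For $v\in\fh$, write $v^{1,0}=iV_v$. The endomorphism $A_v=\nabla V_v$ of $T_S$ is Hermitian. Put $\mu_v=\tr A_v$. The Einstein equation gives $W\mu_v=\langle W,V_v\rangle$ for $W\in T_S$. Computing a bracket and its divergence, we get
\begin{equation}\label{bracket}
A_vV_w-A_wV_v=iV_{[v,w]},\qquad \mu_{[v,w]}=-2\Imm\langle V_v,V_w\rangle .
\end{equation}

Let $\widehat T=T_S\oplus\C$ with the direct sum metric. Give it the holomorphic structure of the Atiyah extension,
$$
\bar\partial_{\overline W}(V,\mu)=(\bar\partial_{\overline W}V,\ \overline W\mu-\langle V,W\rangle).
$$
Then $\widehat V_v=(V_v,\mu_v)$ is a holomorphic section, and
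\begin{equation}\label{hat}
\nabla_W\widehat V_v=(A_vW+\mu_vW,\ \langle W,V_v\rangle).
\end{equation}
The second fundamental form of the extension is parallel and $g$ is Einstein. So $\widehat T$ has bounded mean curvature.

Let $s$ be a nowhere vanishing holomorphic section of a direct sum of tensor powers of $\widehat T$. We write
$$
\nabla s=\lambda\otimes s+R,\qquad \lambda=\partial\log|s|^2,\qquad r=1+|R|/|s| .
$$
Thus $R$ is orthogonal to $s$. All the constants in the symbols $O(\cdot)$ below are uniform on $\widetilde S$.

\begin{lemma}\label{lemma-liouville}
Let $s$ be such a section on $\widetilde S$, and let $\tau$ be a holomorphic section of $T_{\widetilde S}^{\otimes l}$ with $l\geq1$. Assume that $\pi_1(S)$ acts on $s$ and $\tau$ by the same character, that $|\tau|\leq|s|$, and that $|\lambda|=O(r)$. Then $\tau=0$.
\end{lemma}

\begin{proof}
The form $\lambda$ descends to $S$. Bochner's formula gives
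$$
\Delta\log|s|^2\geq|R|^2/|s|^2-C\geq c|\lambda|^2-C' .
$$
Integrating against $\chi_j^2$, we obtain $c\|\chi_j\lambda\|^2\leq C'\vol(S)+2\|\chi_j\lambda\|\,\|\partial\chi_j\|$. Hence $\lambda\in L^2(S)$.

Suppose that $\tau\neq0$. Outside its zeros we have $\Delta\log|\tau|^2\geq l$, because $\Ric g=-g$. The function $\psi=\log(|s|^2/|\tau|^2)\geq0$ descends to $S$. Put $\zeta=(1-\epsilon\psi)_+$, which vanishes near the zeros of $\tau$. Integration by parts gives
\begin{align*}
l\int\chi_j^2\zeta^2&\leq-2\,\mathrm{Re}\int\chi_j\zeta\,\big\langle\zeta\,\partial\chi_j-\epsilon\chi_j\,\partial\psi,\ \lambda-\partial\psi\big\rangle\\
&\leq2\|\partial\chi_j\|\,\|\lambda\|+\epsilon^{-1}\|\partial\chi_j\|^2+\epsilon\|\lambda\|^2 .
\end{align*}
In the second line, the two terms linear in $\partial\psi$ have been absorbed by $-2\epsilon\int\chi_j^2\zeta|\partial\psi|^2$. Letting $j\to\infty$ and then $\epsilon\to0$, we find $\vol(S)=0$, which is absurd.
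\end{proof}

The next lemma follows Nadel's idea \cite{Nad90} of taking the determinant of an abelian ideal. The new point is the bound on $\lambda$.

\begin{lemma}\label{lemma-semisimple}
The Lie algebra $\fh$ is semisimple.
\end{lemma}

\begin{proof}
Otherwise the derived series of the radical ends with a non-zero abelian ideal $\mathfrak a$, which is invariant under $\pi_1(S)$. Let $v_1,\dots,v_l$ be a basis of $\mathfrak a$, and put
$$
\tau=V_1\wedge\dots\wedge V_l,\qquad s=\widehat V_1\wedge\dots\wedge\widehat V_l .
$$
By \eqref{bracket}, we have $A_iV_j=A_jV_i$ and the products $\langle V_i,V_j\rangle$ are real.

We first check that $\tau\neq0$. Near a general point $x$ the $V_i$ span a subbundle $N$. If $v\in\mathfrak a$ vanishes at $x$, then $A_v(x)$ has image in $N$ and kills $N$. Being Hermitian, it is zero, so $v=0$. Thus the $V_i(x)$ are independent over $\mathbb R$. Their Gram matrix is real, so they are independent over $\C$. We now remove the zeros of $\tau$ from $S$.

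By Lemma \ref{lemma-liouville}, a contradiction will follow from $|\lambda|=O(r)$. Fix a point. After a real change of basis, we may assume that the $\widehat V_i$ are orthonormal there and that $\mu_i=0$ for $i\geq2$. Then there is an orthonormal basis $e_j$ of $T_S$ with
$$
V_1=te_1,\qquad t^2+\mu_1^2=1,\qquad V_i=e_i\quad(2\leq i\leq l).
$$
The orthogonal complement of the $\widehat V_i$ is spanned by $(\mu_1e_1,-t)$ and the vectors $(e_m,0)$ with $m>l$. The components of the $\nabla\widehat V_i$ in this complement are bounded by $|R|/|s|$. So \eqref{hat} gives, for all $i$ and $j$,
$$
\langle A_ie_j,e_m\rangle=O(r)\quad(m>l),\qquad \mu_1\langle A_ie_j,e_1\rangle=O(r).
$$
It also gives $\lambda(W)=\sum_i\langle W,A_iV_i\rangle+O(|W|)$. Hence $\lambda(e_m)=O(r)$ for $m>l$, and $\mu_1\lambda(e_1)=O(r)$. Finally,
\begin{align*}
\lambda(V_j)&=\sum_i\langle A_jV_i,V_i\rangle+O(1)\\
&=\mu_j-\mu_1^2\langle A_je_1,e_1\rangle-\sum_{m>l}\langle A_je_m,e_m\rangle+O(1)=O(r).
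\end{align*}
These estimates bound every component of $\lambda$.
\end{proof}

Let $K$ be the Killing form of $\fh$. Choose a $K$-orthogonal basis $v_a$ with $K(v_a,v_a)=\epsilon_a=\pm1$. The tensors
$$
\sigma=\sum\epsilon_aV_a\otimes V_a,\quad P=\sum\epsilon_a\langle\,\cdot\,,V_a\rangle V_a,\quad \Xi=\sum\epsilon_a\mu_aV_a,\quad Q=\sum\epsilon_a\mu_a^2
$$
are $\fh$-invariant and descend to $S$. At a given point $x$, let $z=\sum\epsilon_a\mu_a(x)v_a\in\fh$. At $x$ we have $K(z,v)=\mu_v$, $V_z=\Xi$ and $\tr A_z=K(z,z)=Q$.

\begin{proposition}\label{proposition-casimir}
The holomorphic tensor $\sigma$ vanishes.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lemma-liouville} to $\tau=\sigma$ and to the section $s=(1,\sum\epsilon_a\widehat V_a\otimes\widehat V_a)$ of $\sO_S\oplus\widehat T^{\otimes2}$. Put $m=|s|$, so that
$$
m^2=1+|\sigma|^2+2|\Xi|^2+Q^2 .
$$
We have to show that $|\lambda|m^2=O(rm^2)$.

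\medskip

{\em Step 1: The lower components.} Let $k_{ab}=\langle V_a,V_b\rangle$. By \eqref{bracket},
$$
|P|^2-|\sigma|^2=2\sum\epsilon_a\epsilon_b(\Imm k_{ab})^2=\tfrac12\sum\epsilon_a\epsilon_bK([z,v_a],v_b)^2=-\tfrac12Q .
$$
Hence $|P|=O(m)$. By \eqref{hat}, the components of $\nabla_Ws$ in $T_S^{\otimes2}$, $T_S\otimes\C$ and $\C\otimes\C$ are
$$
\nabla_W\sigma+W\otimes\Xi+\Xi\otimes W,\qquad (A_z+Q+P)W,\qquad 2\langle W,\Xi\rangle .
$$
Comparing with $\nabla s=\lambda\otimes s+R$, we obtain
\begin{gather}
\lambda=O(rm),\qquad Q\lambda=O(rm),\qquad \lambda\otimes\Xi=A_z+O(rm),\notag\\
\nabla\sigma=\lambda\otimes\sigma+O(rm).\label{sigma}
\end{gather}
The endomorphism $\Pi=\lambda\otimes\Xi$ has rank at most one, and both $\tr\Pi$ and $\Pi^\star-\Pi$ are $O(rm)$. From
$$
|\Pi|^2=(\tr\Pi)^2+\tr\big(\Pi(\Pi^\star-\Pi)\big)
$$
we get $|\lambda||\Xi|=O(rm)$. It remains to prove that $|\lambda||\sigma|^2=O(rm^2)$.

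\medskip

{\em Step 2: Identities.} Put $(W'\otimes W'')\lrcorner W=\langle W'',W\rangle W'$, and
$$
\Gamma=\sum\epsilon_aA_aV_a,\qquad Y=\sum\epsilon_a\epsilon_bk_{ba}A_aV_b,\qquad Y'=\sum\epsilon_a\epsilon_bk_{ab}A_aV_b .
$$
Since the $A_a$ are Hermitian,
\begin{equation}\label{Y}
\langle\nabla_W\sigma,\sigma\rangle=2\langle W,Y\rangle .
\end{equation}
We now use \eqref{bracket} and the identity $\sum\epsilon_a(\ad v_a)^2=\mathrm{id}$. Exchanging $a$ and $b$ in $Y$ gives
\begin{equation}\label{YY}
Y-Y'=-\tfrac12\sum\epsilon_a\epsilon_b\,\mu_{[v_a,v_b]}V_{[v_a,v_b]}=\tfrac12\Xi .
\end{equation}
The tensor $\sum_b\epsilon_b[v_a,v_b]\otimes v_b$ is antisymmetric. Therefore
$$
\sum_b\epsilon_b\langle A_aV_b,V_b\rangle=\langle V_a,\Gamma\rangle+i\sum_b\epsilon_b\langle V_{[v_a,v_b]},V_b\rangle=\langle V_a,\Gamma\rangle+\tfrac12\mu_a .
$$
Expanding $\nabla_{V_b}\sigma$, we deduce that
\begin{equation}\label{contraction}
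\sum_b\epsilon_b(\nabla_{V_b}\sigma)\lrcorner V_b=Y'+\sigma\lrcorner\Gamma+\tfrac12\Xi .
\end{equation}

\medskip

{\em Step 3: Cancellation.} The function $|s|$ is $\fh$-invariant, so the numbers $\lambda(V_b)$ are real. Put $\Lambda=\sum\epsilon_b\lambda(V_b)V_b$. The left hand side of \eqref{contraction} is a contraction of $\nabla\sigma$ with $P$. By \eqref{sigma} and $|P|=O(m)$, it equals $\sigma\lrcorner\Lambda+O(rm^2)$.

The trace of \eqref{sigma} reads $\Xi+\Gamma=\Lambda+O(rm)$. Hence $\sigma\lrcorner\Gamma=\sigma\lrcorner\Lambda+O(rm^2)$ as well. These two terms cancel in \eqref{contraction}, and so $Y'=O(rm^2)$. Now \eqref{sigma}, \eqref{Y} and \eqref{YY} give $|\lambda||\sigma|^2=O(rm^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-killing}]
We may assume that $\fh\neq0$. Let $\fk\subset\fh$ be the isotropy algebra of a point $x$. It preserves the scalar product on $\fh$ given by $1$-jets at $x$, so $K$ is negative definite on $\fk$. Write $\fh=\fk\oplus\mathfrak m$ with $\mathfrak m=\fk^\perp$.

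The real tensor $\sum\epsilon_av_a\otimes v_a$ at $x$ is the inverse of $K|_{\mathfrak m}$, transported to $\fh\cdot x$. Its $(2,0)$-part is $-\sigma=0$. Hence $\fh\cdot x$ is a complex subspace, which we identify with $N_{1,x}=\{V_v(x):v\in\fh\}$. By \eqref{bracket},
$$
K([z,w],v)=-2\Imm\langle V_w,V_v\rangle ,
$$
so $\fk$ is the centraliser of $z$. In particular $z\in\fk$, that is, $\Xi(x)=0$. This holds at every point. Differentiating $\Xi=0$, we get $A_z=-P$.

We now work on the dense open set where $N_1$ is a holomorphic subbundle. For $w\in\fk$, the endomorphism $A_w(x)$ has image in $N_1$, so it vanishes on $N_1^\perp$.

Let $\mathfrak t$ be a maximal abelian subalgebra of $\fk$. It contains $z$, so it is a Cartan subalgebra of $\fh$. The kernel $\mathfrak q$ of $\fh_\C\to N_{1,x}$ is a subalgebra with $\mathfrak q\cap\bar{\mathfrak q}=\fk_\C$ and $\mathfrak q+\bar{\mathfrak q}=\fh_\C$. Thus $\mathfrak q$ is parabolic with Levi factor $\fk_\C$.

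For $w\in\mathfrak t$, the endomorphism $A_w$ acts on $N_{1,x}=\fh_\C/\mathfrak q$ as $i\ad w$. Denote its eigenvalues by $\alpha(w)$. Up to the factor $i$, the forms $\alpha$ are the roots of the nilradical of $\bar{\mathfrak q}$. So each of them has positive scalar product with their sum, for the metric $-K$ on $\mathfrak t$. Since
$$
K(z,w)=\tr A_w=\sum\alpha(w),
$$
we obtain $\alpha(z)<0$ for every $\alpha$. Hence $P=-A_z$ is positive definite on $N_1$, which means that $K$ is positive definite on $\mathfrak m$. Therefore $\fh=\fk\oplus\mathfrak m$ is a Cartan decomposition. A compact ideal would vanish on an open set, so there is none. Thus $(\fh,\fk)$ is the symmetric pair of a bounded symmetric domain $\sH$.

The second fundamental form $T_S\otimes N_1\to N_1^\perp$ is invariant under $z$. The weights of $A_z$ are strictly negative on the source and zero on the target. So this form vanishes, and $N_1$ is parallel. By analyticity it extends to a parallel subbundle on all of $S$. Put $N_2=N_1^\perp$. A Killing field of $S_1\times S_2$ which is tangent to $S_1$ is pulled back from $S_1$. The description of $S_1$ and $\fh$ therefore holds on a dense open set, and by analyticity everywhere.
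\end{proof}

\section{Basic tensors and monodromy}

In this section $\sF$ is a regular holomorphic foliation of codimension $p$ on a quasi-projective manifold $U$, with a transverse K\"ahler--Einstein metric $T$. We fix a snc projective compactification $X$ of $U$ and a K\"ahler form $\omega$ on $X$, and we put $n=\dim X$.

\begin{lemma}\label{lemma-schwarz}
The subbundle $\sF\subset T_U$ is algebraic, and $\int_UT^j\wedge\omega^{n-j}<\infty$ for all $j$. If $p=n$, then $(U,T)$ is parabolic of finite volume.
\end{lemma}

\begin{proof}
Take a chart in which $X\setminus U=\{z_1\cdots z_l=0\}$. For $|I|=p$, let $e^{\psi_I}$ be the coefficient of $i^{p^2}dz_I\wedge d\bar z_I$ in $T^p$. Locally on $U$ we have $\psi_I=\phi+\log|u_I|^2$, where $T=\ddb\phi$ and $\sum u_Idz_I$ is a holomorphic form defining $\sF$. On slices parallel to the $z_I$-plane, $(\ddb\psi_I)^p$ has density $e^{\psi_I}$ outside the zeros of $u_I$. The Ahlfors--Schwarz lemma for pseudo-volume forms \cite[\S2.4]{Kob98} gives
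$$
\psi_I+\log|z_1\cdots z_l|^2\leq C .
$$
So the left hand side extends to a psh function on the chart, or is identically $-\infty$. Thus $T$ has finite mass, and its trivial extension to $X$ is closed by the Skoda--El Mir theorem. The integrals are finite by \cite[Prop.1.6]{BEGZ10}.

The divisors of the non-zero $u_I$ also have finite mass, so they extend by Bishop's theorem. After multiplication by a meromorphic function on the chart, a ratio $u_I/u_J$ becomes a unit $q$ outside the boundary, and $\log|q|$ is a difference of psh functions on the chart. Then $\ddb\log|q|$ is a combination of the currents $[z_i=0]$. Hence $q$ has moderate growth and is meromorphic. So the Pl\"ucker coordinates of $\sF$ are meromorphic on $X$, and $\sF$ is algebraic.

If $p=n$, put $\chi_j=(1+j^{-1}\log|s_{X\setminus U}|^2)_+$. Then $\ddb\chi_j\geq-C\omega/j$, and
$$
\int i\partial\chi_j\wedge\bar\partial\chi_j\wedge T^{n-1}=-\int\chi_j\,\ddb\chi_j\wedge T^{n-1}\leq\frac Cj\int_U\omega\wedge T^{n-1}\to0 .\qedhere
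$$
\end{proof}

An \emph{invariant tensor} is a real-analytic basic tensor defined on some dense Zariski open subset of $U$. Let $\fh$ be the sheaf of holomorphic Killing fields of the local leaf spaces which preserve every invariant tensor. By Nomizu's first theorem and analytic continuation, $\fh$ is a locally constant sheaf of Lie algebras. It replaces Molino's commuting sheaf, whose construction requires completeness.

A real-analytic basic tensor on a finite \'etale cover is also preserved by $\fh$. Indeed, the elementary symmetric products of its branches are invariant tensors. So the flows of $\fh$ permute the branches, and by continuity they fix each one.

By Lemma \ref{lemma-schwarz}, there is a quasi-projective submanifold $S\subset U$ of dimension $p$ transverse to $\sF$, and Theorem \ref{theorem-killing} applies to $(S,T|_S,\fh|_S)$. The parallel splitting extends to $\widetilde U$ by analyticity. It descends to $U$, because its first summand is spanned by $\fh$. We obtain a splitting $T_U/\sF=N_1\oplus N_2$, a decomposition $T=T_1+T_2$, and a developing map with its monodromy,
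$$
\Phi:\widetilde U\to\sH,\qquad \rho:\pi_1(U)\to\Aut(\sH).
$$
We have $\fh=\Ad\rho$ and $\sF=\ker d\Phi\cap\sG$, where $\sG=\ker T_2$.

\begin{proposition}\label{proposition-algebraic}
The foliation $\sG$ is defined by a dominant rational map $f:U\dashrightarrow B$ with irreducible general fibres.
\end{proposition}

\begin{proof}
The form $T_2$ is a transverse K\"ahler--Einstein metric for $\sG$. So $\sG$ is an algebraic subbundle, by Lemma \ref{lemma-schwarz}. Since $\fh$ has finite rank, it is cut out among all Killing fields by finitely many invariant tensors $\tau_i$, among which we include the complex structure. We shrink $U$ so that they are defined everywhere.

We claim that every point has a flow box for $\sG$ in which each leaf has a bounded number of plaques. The argument is the usual one for rigid geometric structures \cite{Gro88}. On the bundle of transverse unitary frames, let $J_l$ be the collection of components of $\nabla^j\mathrm{Rm}$ and $\nabla^j\tau_i$ for $j\leq l$. Here $\nabla$ is the Levi-Civita connection. Call two frames \emph{equivalent} if all the $J_l$ agree on them. The flows of $\fh$ are locally transitive on the factor $S_1$. Hence a frame at one point of a leaf of $\sG$ has an equivalent frame at every other point of that leaf.

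Consider the frame bundle of a local leaf space $S_1\times S_2$ of $\sF$. The algebra $\fh$ acts locally freely on it. By Nomizu's second theorem and analyticity, for each frame $e$ there is an $l$ with $\ker d_eJ_l=\fh\cdot e$. Since $J_l$ is $\fh$-invariant, it has constant rank near $e$. So $e$ has a neighbourhood in which equivalent frames lie over the same point of $S_2$. The fibres of the frame bundle are compact. Finitely many such neighbourhoods therefore cover all the frames over a small open set, and the claim follows.

In particular the leaves of $\sG$ are closed in $U$. Let $q$ be their codimension, and let $\Sigma$ be a small transversal which meets each leaf at most $c$ times. Denote by $\ell_y$ the leaf through $y$. The transverse measure $T_2^q$ is holonomy invariant, so
$$
\int_\Sigma\Big(\int_{\ell_y}\omega^{n-q}\Big)\,T_2^q(y)\leq c\int_UT_2^q\wedge\omega^{n-q}<\infty .
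$$
By the theorems of Bishop and Chow, $\ell_y$ is algebraic for almost every $y\in\Sigma$. The subvarieties of dimension $n-q$ tangent to $\sG$ form countably many algebraic families. So one of these families covers $X$, and it defines $f$.
\end{proof}

Regard $\fh_\C$ as the algebra of holomorphic vector fields on the compact dual of $\sH$. Then $\fh$ is a polarised real variation of Hodge structure of weight $0$. At $y\in\widetilde U$, the space $F^0$ consists of the fields vanishing at $\Phi(y)$, and $F^1$ of those vanishing there to order two.

We need the following fact from mixed Hodge theory. For a polarised real variation $\mathbb V$ of weight $0$ on a quasi-projective manifold $U$, the group $H^1(U,\mathbb V)$ has a real mixed Hodge structure of weights $\geq1$. Moreover $F^1H^1$ lies in the image of the first hypercohomology group of the complex
$$
F^1\to F^0\otimes\Omega^1_U\to F^{-1}\otimes\Omega^2_U\to\cdots .
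$$
This is part of Saito's theory \cite{Sai90a}. We use it without assuming quasi-unipotent monodromy; see \cite[\S1]{Sai90b} and \cite{SS} for the theory with real exponents.

\begin{proposition}\label{proposition-rigid}
For every finite \'etale cover $U'\to U$ we have $H^1(U',\fh)=0$.
\end{proposition}

\begin{proof}
A real mixed Hodge structure with weights $\geq1$ and $F^1=0$ is zero. So it suffices to show that every class in $F^1H^1$ vanishes.

On a fine covering $(U_\alpha)$, such a class is given by sections $b_{\alpha\beta}$ of $F^1$ and closed sections $\eta_\alpha$ of $F^0\otimes\Omega^1$, with $\eta_\alpha-\eta_\beta=db_{\alpha\beta}$. Write $\eta_\alpha=ds_\alpha$, where $s_\alpha:U_\alpha\to\fh_\C$ is holomorphic. The class is represented by the flat cocycle
$$
c_{\alpha\beta}=s_\alpha-s_\beta-b_{\alpha\beta}.
$$
Evaluate the vector field $s_\alpha(y)$ at $\Phi(y)$. Since $\eta_\alpha$ has values in $F^0$, the result is constant along the fibres of $\Phi$. It therefore defines a holomorphic vector field $\xi_\alpha$ on $\Phi(U_\alpha)$, and $\xi_\alpha-\xi_\beta=c_{\alpha\beta}$. We have to show that $\xi_\alpha\in\fh_\C$.

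We prove by induction on $l$ that, at every point, the $l$-jet of $\xi_\alpha$ is the $l$-jet of an element of $\fh_\C$. This is clear for $l=0$. Suppose that it holds for $l-1$. The obstruction at order $l$ is a section of
$$
(S^lN_1^\star\otimes N_1)/\fh_l ,
$$
where $\fh_l$ consists of the terms of degree $l$ of the elements of $\fh_\C$ with zero $(l-1)$-jet. This section does not depend on $\alpha$. Identifying the quotient with $\fh_l^\perp$, we obtain a real-analytic basic tensor on $U'$. It is preserved by $\fh$, so its value at each point is fixed by the isotropy algebra $\fk$.

For $l\geq2$ there is no non-zero fixed vector, because $\fk$ contains the scalar multiplication by $i$ on $N_1$. For $l=1$, Schur's lemma shows that a fixed vector is a scalar on each irreducible factor of $\sH$. It then lies in $\fh_1=\fk_\C$. In both cases the obstruction vanishes.

An element of $\fh_\C$ is determined by its $2$-jet. So $\xi_\alpha$ agrees to infinite order with a single element of $\fh_\C$, and the cocycle is a coboundary.
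\end{proof}

\begin{proposition}\label{proposition-integral}
The representation $\rho$ satisfies condition (c) of Definition \ref{definition-standard}.
\end{proposition}

\begin{proof}
The vanishing of $H^1$ is Proposition \ref{proposition-rigid}. Fix a factor $G_i$, acting on the irreducible domain $\sH_i$, and let $\mathbf G$ be its complexification. It is a simple group of adjoint type.

By Chevalley's theorem, the Zariski closure of the image of $\rho_i$ is the stabiliser of a line $\C w$ in a representation of $\mathbf G$. Choose a $G_i$-equivariant family of Hermitian norms $|\cdot|_x$ on this representation, indexed by $x\in\sH_i$. The form $d\log|w|_x$ defines a real-analytic basic $1$-form on $U'$. It is fixed by $\fk$, so it is zero. Thus the orbit $G_iw$ is bounded. As $G_i$ is generated by unipotent elements, it fixes $w$. This proves Zariski density.

Since $H^1(U',\Ad\rho_i)=0$, the conjugacy class of $\rho_i$ is open in $\mathrm{Hom}(\pi_1(U'),\mathbf G)$. By Zariski density it is also closed. The same holds for all the Galois conjugates of $\rho_i$. We now apply three theorems.
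\begin{itemize}
\item The representations which are quasi-unipotent at infinity are Zariski dense in $\mathrm{Hom}(\pi_1(U'),\mathbf G)$ \cite{EK23}. So $\rho_i$ is quasi-unipotent at infinity.
\item An irreducible, cohomologically rigid representation into a semisimple group which is quasi-unipotent at infinity is integral. This is \cite{KP22}, extending \cite{EG18}. Cohomological rigidity is the vanishing of the intersection cohomology $IH^1$ of $\Ad\rho_i$, which is a subspace of $H^1(U',\Ad\rho_i)$. So $\rho_i$ is defined over a ring of algebraic integers.
\item Every reductive representation into $\mathbf G$ can be deformed to one underlying a polarised complex variation of Hodge structure \cite[Ch.10]{Moc06}. So all the Galois conjugates of $\Ad\rho_i$ underlie such variations.
\end{itemize}

We conclude by Simpson's construction \cite[Thm.5]{Sim92}. By Zariski density, $\Ad\rho_i$ and its Killing form are defined over the trace field. Each Galois conjugate is irreducible and preserves both a Hermitian form and a symmetric form. So the trace field is totally real, and each conjugate is a real variation of weight $0$, polarised by the Killing form up to sign. Multiply the Killing form by an element of the field with the required signs, and restrict scalars to $\Q$. This gives a polarised rational variation. By integrality it contains an invariant lattice. It has $\Ad\rho_i$ as a summand. By irreducibility, the Hodge structure on this summand is the one defined by $\Phi$.
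\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{theorem-main}]
Take $\sH$, $\Phi$ and $\rho$ as in Section 5, and take $f$ from Proposition \ref{proposition-algebraic}. Shrink $U$ so that $f$ is a smooth morphism; this does not change $\fh$. Condition (a) holds by construction. A rational first integral of $\sF$ is an invariant tensor. It is therefore annihilated by $\fh$, hence constant along $\sG$. This gives (b). Condition (c) is Proposition \ref{proposition-integral}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-log}]
By Proposition \ref{proposition-KE} and Theorem \ref{theorem-main}, $S_u$ is a standard foliation of codimension $p$. It remains to compute the Kodaira dimensions.

Suppose that $\dim\sH>0$, and let $s\in H^0(X,L^{\otimes m})$ with $m\geq1$. As in Bogomolov's argument, $s^{1/m}u$ is a logarithmic form on a resolution of a cyclic cover. It is closed by Deligne's theorem \cite{Del71}. Hence $s\,u^{\otimes m}$ is an invariant tensor, and so it is fixed by $\fk$. But $\fk$ acts non-trivially on $\det(N_1\oplus N_2)$. Thus $s=0$, and $\kappa(M)=\kappa(L)=-\infty$.

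Suppose that $\sH$ is a point. After blowing up, we may assume that $f:X\to B$ is a morphism onto a projective manifold of dimension $p$. Let $\eta$ be a non-zero rational $p$-form on $B$, and write $f^\star\eta=s\,u$ with $s$ a rational section of $L$. At the generic point of an $f$-horizontal divisor, $f^\star\eta$ has neither a zero nor a pole as a section of $\Omega^p_X(\log E)$. So the horizontal part of $\mathrm{div}(s)-D\sim_\Q M$ is anti-effective. Since $M$ is nef on the general fibre, this part is zero.

Pass to an equidimensional birational model of $f$ with smooth base. By Zariski's lemma, the nef vertical divisor $\mathrm{div}(s)-D$ becomes the pull-back of a nef $\Q$-divisor on the base. That divisor has numerical dimension $p$, so it is big. Hence $\kappa(M)=p$. Finally $\kappa(M)\leq\kappa(L)\leq p$ by the Bogomolov--Sommese inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary-lc}]
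Let $\pi:X\to Y$ be a log resolution with exceptional divisor $E$, and let $L\subset\Omega^p_X(\log E)$ be the saturation of the image of $\pi^\star\sA$. Choose $m\geq1$ such that $\sA^{[m]}$ is locally free. By \cite[Lemma 4.1]{CH22} there is a non-zero morphism $\pi^\star\sA^{[m]}\to L^{\otimes m}$. So Theorem \ref{theorem-log} applies with $M=\frac1m\pi^\star\sA^{[m]}$.
\end{proof}

\end{document}
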